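\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Uc}{\mathcal U}
\newcommand{\cj}{\mathsf C}
\newcommand{\en}{\mathfrak e}
\newcommand{\hn}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Global dynamics of a singularly perturbed Gross-Pitaevskii equation]
{On the global dynamics and the unstable black solitons of a singularly perturbed Gross-Pitaevskii equation}
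\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional Gross-Pitaevskii equation with a Dirac potential. We prove that every stationary state which does not minimize the energy is linearly and nonlinearly unstable, as expected by Ianni, Le Coz and Royer. For a repulsive potential of any strength, we show that every finite energy solution converges locally to the set of stationary states, outside a set of times of density zero. No smallness, symmetry or decay is assumed. For every attractive potential this is false, because time-periodic solutions exist. The convergence follows from a rigidity theorem for invariant measures, which rests on the concavity of the solution map of the Marchenko equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long time behavior of the solutions $u:\R\times\R\to\C$ of
\begin{equation}\label{gp}
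iu_t+u_{xx}-\gamma\delta u+(1-|u|^2)u=0,\qquad |u|\to1\ \text{ as }|x|\to\infty,
\end{equation}
where $\gamma\neq0$ and $\delta$ is the Dirac mass at the origin. The energy
\[
E_\gamma(u)=\frac12\|u'\|_{L^2}^2+\frac\gamma2|u(0)|^2+\frac14\|1-|u|^2\|_{L^2}^2
\]
is defined on $\mathcal E=\{u\in H^1_{\rm loc}(\R):u'\in L^2,\ 1-|u|^2\in L^2\}$, which carries the distance
\[
d_0(u,v)=\|u'-v'\|_{L^2}+|u(0)-v(0)|+\||u|^2-|v|^2\|_{L^2}.
\]
Ianni, Le Coz and Royer \cite[Theorem 1.1]{ILR} proved that \eqref{gp} is globally well-posed in $\mathcal E$ and that $E_\gamma$ is conserved. They also determined the set $\Sc_\gamma$ of stationary states \cite[Proposition 5.1]{ILR}. With $c_\gamma=2^{-1/2}\sinh^{-1}(-2\sqrt2/\gamma)$, it consists of the phase rotations of
\[
\kappa=\tanh\frac x{\sqrt2},\qquad b_\gamma=\tanh\frac{|x|-c_\gamma}{\sqrt2},\qquad\text{and, if $\gamma<0$,}\quad\tilde b_\gamma=\coth\frac{|x|+c_\gamma}{\sqrt2}.
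\]
The set $\mathcal G_\gamma$ of minimizers of $E_\gamma$ is the orbit of $b_\gamma$ for $\gamma>0$ and that of $\tilde b_\gamma$ for $\gamma<0$.

\subsection{The Black Solitons}

By \cite[Theorem 1.3]{ILR}, $\mathcal G_\gamma$ is stable for $d_0$, and $\kappa$ is linearly unstable when $\gamma>0$. The authors expected all non-minimizing states to be unstable. For $\gamma<0$ this left open the cases of $\kappa$ and $b_\gamma$, and nonlinear instability was not proved in any case. We complete the classification.

\begin{theorem}[Stability/Instability]\label{th-inst}
Let $\gamma\ne0$. A stationary state is orbitally stable if and only if it belongs to $\mathcal G_\gamma$. More precisely, let $\phi=\kappa$, or let $\gamma<0$ and $\phi=b_\gamma$.
\begin{itemize}
\item[(i)] \emph{(Linear instability)} The linearized equation at $\phi$ has a square integrable mode growing like $e^{\lambda t}$, with $\Re\lambda>0$. For $\phi=\kappa$ and $\gamma<0$, there is one with $\lambda\notin\R$. For $\phi=b_\gamma$, one can take
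\[
\lambda=\frac{|T|}2\big(\sqrt{4-3T^2}-|T|\big),\qquad T=b_\gamma(0).
\]
\item[(ii)] \emph{(Nonlinear instability)} There are $\eps>0$ and solutions $u_n$ such that $\|u_n(0)-\phi\|_{H^1}\to0$ and $\sup_{t\geq0}\inf_\theta d_0(u_n(t),e^{i\theta}\phi)\geq\eps$.
\end{itemize}
\end{theorem}

For small smooth potentials, real and oscillatory instabilities of the kink were found by Pelinovsky and Kevrekidis \cite{PK}. We use the explicit solutions of the unperturbed linearized equation, which also appear in \cite{PK}, to reduce the eigenvalue problem to an algebraic equation for every $\gamma$. Part (ii) then follows by Grenier's method \cite{Gr}.

\subsection{The Global Dynamics}

Our main result is not restricted to a neighborhood of the stationary states.

\begin{theorem}[Convergence to the Black Solitons]\label{th-conv}
Let $\gamma>0$. For all $E_0>0$ and $R>0$, the solutions of \eqref{gp} satisfy
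\[
\lim_{T\to+\infty}\ \sup_{E_\gamma(u(0))\leq E_0}\ \frac1T\int_0^T\inf_{\phi\in\Sc_\gamma}\|u(t)-\phi\|_{H^1(-R,R)}\,dt=0 .
\]
If $E_0<E_\gamma(\kappa)=2\sqrt2/3$, then $\Sc_\gamma$ can be replaced by $\mathcal G_\gamma$.
\end{theorem}

In particular, every finite energy solution tends to $\Sc_\gamma$ in $H^1_{\rm loc}$ as $t\to+\infty$ in a set of density one, and every periodic solution is stationary. The threshold $E_\gamma(\kappa)$ is optimal, since $\kappa$ is a solution. The sign condition is also necessary.

\begin{proposition}[Breathers]\label{prop-breather}
For every $\gamma<0$, equation \eqref{gp} has non-stationary time-periodic solutions in $\mathcal E$. Hence Theorem \ref{th-conv} fails for every $\gamma<0$.
\end{proposition}

\begin{remark}
A statement uniform in $u(0)$ must involve a time average, as one sees by translating a solution in time. For a single solution one expects more, namely convergence along all times to one of the two orbits in $\Sc_\gamma$. We do not prove this. Theorem \ref{th-conv} does not exclude infinitely many, increasingly rare, excursions.
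\end{remark}

For $\gamma=0$, dark and black solitons are asymptotically stable in the energy space \cite{BGS,GS}, and inverse scattering describes localized solutions \cite{CJ}. With a Dirac potential, inverse scattering applies to even solutions, which solve an integrable Robin problem; see \cite{DP,LL} for the case of a zero background. This reduction is not available for general data. For stationary flows past an impurity we refer to \cite{ALM} and to the work of Hakim, Mari\c s, and Antonelli and Caliaro discussed there. Global attraction for arbitrary data was proved by Komech and Komech \cite{KK} for a Klein-Gordon field with a point nonlinearity. Like them we classify non-radiating solutions, but here the equation is nonlinear on the whole line.

Theorem \ref{th-conv} is deduced from the fact that every invariant probability measure is carried by $\Sc_\gamma$. A typical solution for such a measure is exponentially localized. On each half-line its Marchenko kernel $k$ then solves a linear equation $k_x=-\mu(D_t)k$, where $\mu-2$ and $\mu^2-2\mu$ are Fourier multipliers obeying the maximum principle. The solution $u$ is recovered from $k$ through a concave map. An argument in the spirit of the C\'ordoba-C\'ordoba inequality \cite{CC} therefore yields pointwise inequalities for $u$. For $\gamma>0$, their averages are compatible with the jump condition at the origin only if $u$ is stationary.

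The Lax pair and the Marchenko equation are those of Zakharov and Shabat \cite{ZS,FT}. The density in Lemma \ref{lem-density} is a version of the low regularity energies of \cite{KVZ,KL}. The monotonicity argument of Section \ref{sec-loc} follows \cite{MM,BGS}. We have not seen the concavity argument elsewhere.

Section \ref{sec-prelim} contains preliminaries. Localization is proved in Section \ref{sec-loc}, and the Marchenko kernel is studied in Section \ref{sec-march}. We prove Theorem \ref{th-conv} in Section \ref{sec-conv}, and Theorem \ref{th-inst} and Proposition \ref{prop-breather} in Section \ref{sec-inst}.

\begin{notation}
We identify $\C$ with $\R^2$, with scalar product $z\cdot w=\Re(z\bar w)$. Complex conjugation is denoted by $\cj$. Every real linear map of $\C$ has the form $\alpha+\beta\cj$, and ${}^T$ denotes transposition. We set
\[
\rho=|u|^2,\qquad\eta=1-\rho,\qquad j=\Im(\bar uu_x),\qquad\en=|u_x|^2+\eta^2 .
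\]
\end{notation}

\section{Preliminaries}\label{sec-prelim}

\subsection{Conservation Laws}

From now on we replace $u(t,x)$ by $u(t,\sqrt2x)$ and set $g=\gamma/\sqrt2$. The equation becomes
\begin{equation}\label{eq}
iu_t+\tfrac12u_{xx}+\eta u=0\quad(x\neq0),\qquad u_x(t,0^+)-u_x(t,0^-)=2gu(t,0),
\end{equation}
and the energy is a multiple of $\int\en\,dx+2g|u(0)|^2$.

We use two further facts from \cite{ILR}. First, $u(t)-u(0)\in H^1$ \cite[Propositions 3.8 and 4.2]{ILR}. Second, every solution is a limit, for $d_0$ and in $L^\infty$, locally uniformly in time, of solutions for which $u_t$ and $u_{xx}|_{x\ne0}$ are continuous with values in $L^2$ \cite[Theorem 1.1, Lemma 2.6 and Proposition 4.5]{ILR}. It thus suffices to check local conservation laws on these regular solutions.

We have $\rho_t+j_x=0$ and, for $\chi\in C_0^\infty(\R)$ with $\chi(0)=0$,
\begin{equation}\label{virial}
\frac d{dt}\int\chi j=\int\chi'\Big(|u_x|^2+\frac{\eta^2}2-\eta\Big)-\frac14\int\chi'''\rho+g\chi'(0)\rho(t,0).
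\end{equation}
Consequently, if $f(x)=\int\theta(t)\rho(t,x)\,dt$ with $\theta\in C_0^\infty(\R)$, then
\begin{equation}\label{jumprho}
f''-4gf(0)\delta\in L^1_{\rm loc}(\R).
\end{equation}

Until the end of Section \ref{sec-conv} we assume $g>0$. We fix a sublevel set $\Kc$ of the energy, with the topology of locally uniform convergence. It is bounded in $L^\infty$, compact and metrizable.

\begin{lemma}[Continuity of the Flow]\label{lem-flow}
The flow is continuous from $\R\times\Kc$ to $\Kc$.
\end{lemma}

\begin{proof}
Let $u_n(0)\to u(0)$ in $\Kc$. The functions $\partial_xu_n$ and $\partial_tu_n$ are bounded in $L^\infty_tL^2$ and $L^\infty_tH^{-1}$ respectively. A subsequence of $(u_n)$ therefore converges locally uniformly to a weak solution $v$ with the same bounds. The difference $w=v-u$ vanishes at $t=0$, so it is locally bounded in $H^{-1}$, and hence in $H^1$. Then $|\frac d{dt}\|w\|_{L^2}^2|\lesssim\|w\|_{L^2}^2$, and $w=0$.
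\end{proof}

\subsection{A Positive Conserved Density}

The flux of the energy is not controlled by the energy. The following density does not have this defect.

\begin{lemma}\label{lem-density}
To each $u\in\Kc$ one can associate a function $n$ and a density $\hn$ such that
\begin{equation}\label{h1}
\eta^2+|u-n|^2+|n_x|^2\lesssim\hn,\qquad\int_x^\infty\hn\lesssim\int_x^\infty\en .
\end{equation}
Moreover, along the flow, for $0<a<b$ and $t,t'\in\R$,
\begin{equation}\label{h2}
\int_b^\infty\hn(t)\lesssim\int_a^\infty\en(t')+\frac1{b-a}\Big|\int_{t'}^t\!\int_a^\infty\en\Big|.
\end{equation}
The constants depend only on $\Kc$.
\end{lemma}

\begin{proof}
Fix $y\geq1+2\sup_\Kc\|u\|_{L^\infty}$. By contraction, the equation
\[
m(x)=-\int_x^\infty e^{-2y(s-x)}(u-\bar um^2)(s)\,ds
\]
has a unique solution with $|m|\leq1/2$. It satisfies $m_x=u+2ym-\bar um^2$. For a regular solution $u$ and $x>0$ we have
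\[
m_t=i(yu+\tfrac12u_x)+i(2y^2+\eta)m-i(y\bar u-\tfrac12\bar u_x)m^2 .
\]
Indeed, the difference $Z$ of the two sides is bounded, and \eqref{eq} gives $Z_x=2(y-\bar um)Z$, so $Z=0$. Set
\[
n=\frac{-2ym}{1-|m|^2},\qquad h=\sqrt{y^2+|n|^2}=y\,\frac{1+|m|^2}{1-|m|^2},\qquad h_0=\sqrt{y^2+1}.
\]
The equations for $m$ give $n_x=2h(n-u)$, $h_x=2n\cdot(n-u)$ and $h_t=-\partial_x\Im(\bar un)$. Hence
\[
\hn:=|u-n|^2+(h-h_0)^2=\rho+h_x-2h_0h+y^2+h_0^2
\]
satisfies $\hn_t+\mathfrak j_x=0$ for $x>0$, where
\[
\mathfrak j=\Im\big(\bar u_x(n-u)\big)+2(h-h_0)\Im\big(\bar u(n-u)\big).
\]
Since $(n-u)_x=2h(n-u)-u_x$ and $h\geq y$, we have $|n-u|(x)\leq\int_x^\infty e^{-2y(s-x)}|u_x|\,ds$. Also $h^2-h_0^2=-\eta+O(|n-u|)$. This proves \eqref{h1}. As $|\mathfrak j|\lesssim\hn+\en$, we obtain \eqref{h2} by testing the conservation law with a cutoff increasing from $0$ to $1$ on $[a,b]$.
\end{proof}

\section{Localization of Typical Solutions}\label{sec-loc}

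Let $\Pb$ be an invariant Borel probability measure on $\Kc$, with expectation $\E$. We say that a solution is \emph{localized} if there are $\omega_\pm\in\C$ of modulus $1$ such that, for every $\eps>0$,
\begin{equation}\label{decay}
|u(t,\pm x)-\omega_\pm|\leq C_\eps e^{\eps|t|-x/4},\qquad t\in\R,\ x\geq0.
\end{equation}

\begin{proposition}[Exponential Decay]\label{prop-decay}
$\Pb$-almost every solution is localized.
\end{proposition}

\begin{proof}
We treat $x>0$. Apply Birkhoff's theorem to $\int_R^\infty\en$ and let $R\to\infty$. Almost surely, we get for all $c>0$
\begin{equation}\label{birk}
\frac1T\int_{-T}^T\int_{cT}^\infty\en\,dx\,dt\to0\qquad(T\to+\infty).
\end{equation}
By \eqref{h1} and \eqref{h2}, it follows that $\sup_{|t|\leq T}\int_{2cT}^\infty\eta^2\to0$. Recall that $\eta_x$ is bounded in $L^2$. So, given $0<c\leq1/16$, there is $X>0$ such that $|\eta|\leq1/4$ for $x\geq X+c|t|$.

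In this region the momentum density $\mathfrak p=-\eta j/\rho$ satisfies $\mathfrak p_t+\mathfrak f_x=\frac14\mathfrak r_{xxx}$, where
\[
\mathfrak f=\Big(\rho-\frac12\Big)\frac{j^2}{\rho^2}+\Big(\frac1{4\rho}+\frac1{8\rho^2}\Big)\rho_x^2+\frac{\eta^2}2,\qquad\mathfrak r=\rho-1-\log\rho .
\]
Moreover $|\mathfrak p|\leq\en$, $0\leq\mathfrak r\leq\eta^2$ and $\mathfrak f-\mathfrak r/4\geq\en/4$.

Let $\Phi(x)=(1+e^{-x})^{-1}$, so that $|\Phi'''|\leq\Phi'$. Let $0\leq\chi\leq1$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $A\geq2$ we use the weight
\[
\Psi=\Phi(x-X-A-2c|t|)\,\chi(x-X-c|t|).
\]
The terms in which $\chi$ is differentiated are $O(e^{-A-c|t|})$, so
\[
\frac d{dt}\int\Psi\mathfrak p\geq\frac18\int\Phi'\chi\,\en-Ce^{-A-c|t|}.
\]
By \eqref{birk}, $\int\Psi\mathfrak p$ tends to $0$ along two sequences of times going to $+\infty$ and to $-\infty$. Hence $\iint\Phi'\chi\,\en\,dx\,dt\lesssim e^{-A}$, with constants now depending on $u$ and $c$. Summing over $A$, $A+1,\dots$, and using \eqref{h2}, we get for all $t\in\R$ and $x\geq0$
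\[
\int_t^{t+1}\!\int_x^\infty\en\lesssim e^{2c|t|-x},\qquad\int_x^\infty\hn(t)\lesssim e^{2c|t|-x}.
\]
By \eqref{h1}, $n(t,x)$ has a limit $\omega_+$ as $x\to+\infty$, and $|n-\omega_+|\lesssim e^{c|t|-x/2}$. Since $(u-n)_x$ is bounded in $L^2$, we also have $|u-n|^2\lesssim e^{c|t|-x/2}$. Finally $|\omega_+|=1$, and $\omega_+$ does not depend on $t$ because $u(t)-u(0)\in H^1$.
\end{proof}

\begin{lemma}[Regularity]\label{lem-reg}
A localized solution is smooth for $x\neq0$. For $x\geq x_0>0$ and $t$ in a compact set, all the derivatives of $v=u-\omega_+$ are $O(e^{-x/4})$.
\end{lemma}

\begin{proof}
We prove by induction on $s\in\frac12\mathbb N$ that
\[
\sup_{x\geq x_0}e^{x/4}\|\theta v(\cdot,x)\|_{H^s(\R_t)}<\infty\qquad\text{for all }\theta\in C_0^\infty(\R),\ x_0>0 .
\]
For $s=0$ this follows from \eqref{decay}. Assume it for $s$. The function $w=\theta v$ solves $iw_t+\frac12w_{xx}=f$, with $f=i\theta'v-\theta\eta u$. By the tame product estimate in $H^s\cap L^\infty$, $f$ obeys the same bound as $w$.

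Taking the Fourier transform in $t$ gives $\hat w_{xx}=2\tau\hat w+2\hat f$. We integrate from $+\infty$ if $\tau\leq-1$, and use the Dirichlet Green function of $(x_0,\infty)$ if $\tau\geq1$. In both cases
\[
|\hat w(\tau,x)|\lesssim e^{-|\tau|^{1/2}(x-x_0)}|\hat w(\tau,x_0)|+|\tau|^{-1/2}\int_{x_0}^\infty e^{-(x-x')_+}|\hat f(\tau,x')|\,dx' .
\]
Minkowski's inequality gives the claim for $s+\frac12$ and $x\geq2x_0$. Derivatives in $x$ are then estimated from the equation and by interpolation.
\end{proof}

\section{The Marchenko Kernel}\label{sec-march}

In this section $u$ is a localized solution, restricted to $x\geq0$, and $\omega=\omega_+$. In the proofs we rotate $u$ so that $\omega=1$. We set $M(t,x)=\int_x^\infty\eta(t,s)\,ds$.

\subsection{The Linear Evolution}

Consider the real linear differential operators
\[
L=i(\partial_x-u\cj),\qquad B=\tfrac12(\partial_xL+L\partial_x)+\tfrac i2\eta,
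\]
and denote by $L_0$ and $B_0=L_0\partial_x$ their values for $u\equiv1$. Formally $L$ is symmetric and $B$ is skew-symmetric. Since $[B,L]=(\frac12u_{xx}+\eta u)\cj$, we have $L_t=[B,L]$ for $x>0$.

\begin{lemma}[Transformation Operator]\label{lem-U}
There is an operator $\Uc f(x)=f(x)+\int_x^\infty U(t,x,y)f(y)\,dy$ such that, for $x>0$,
\[
L_0\Uc=\Uc L,\qquad\Uc_t=B_0\Uc-\Uc B .
\]
Its kernel is continuous for $0\leq x\leq y$, and $|U|\leq C_\eps e^{\eps|t|-(x+y)/8}$ for all $\eps>0$. It is smooth for $x>0$. Its derivatives are $O(e^{-(x+y)/8})$ for $x\geq x_0>0$, locally uniformly in $t$. Finally,
\begin{equation}\label{diag}
\Gamma(t,x):=U(t,x,x)=\tfrac12\big(M+(u-1)\cj\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $U=\alpha+\beta\cj$, $v=u-1$, $x=\xi-r$ and $y=\xi+r$. The identity $L_0\Uc=\Uc L$ amounts to
\begin{equation}\label{goursat}
\alpha_\xi=2\Re\beta+\bar v(y)\beta,\qquad\beta_r=2i\Im\alpha+v(y)\alpha,\qquad\beta|_{r=0}=\tfrac12v(\xi).
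\end{equation}
We integrate the first equation from $\xi=+\infty$ and insert the result in the second one. Let $\mathsf v(x)=\sup_{x'\geq x}|v(x')|$. Because $\Im\alpha_\xi=\Im(\bar v\beta)$, we obtain a linear integral equation
\[
\beta=\tfrac12v(\xi)+\mathcal I\beta,\qquad|\mathcal I\beta(\xi,r)|\leq C\int_0^r\mathsf v(r')\int_\xi^\infty|\beta(\xi',r')|\,d\xi'dr',
\]
where $C$ depends only on $\|u\|_{L^\infty}$. For the norm $\sup_\xi e^{\xi/4}|\beta|$ this is a Volterra equation in $r$. By \eqref{decay} and the boundedness of $u$, we have $\int_0^\infty\mathsf v\leq C_\eps+C\eps|t|$.

Iteration thus gives a unique solution, with the stated bound. The bounds on the derivatives follow by differentiating the equation and using Lemma \ref{lem-reg}. For $r=0$, \eqref{goursat} gives $\alpha_\xi=-\eta/2$, which proves \eqref{diag}.

Let $Z=\Uc_t-B_0\Uc+\Uc B$. From $L_t=[B,L]$ we get $L_0Z=ZL$, that is,
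\[
(\partial_x-\cj)Z=(-iZi)(\partial_x-u\cj).
\]
The operator $Z$ is the sum of a differential operator with decaying coefficients and of a Volterra operator with kernel $O(e^{-\xi/4})$. Suppose that the differential part has leading term $(a+b\cj)\partial_x^l$, with $l\geq0$. The terms of order $l+1$ give $b=0$. The complex linear terms of order $l$ then give $a'=0$, so $a=0$. Hence the differential part vanishes. The kernel of $Z$ then solves \eqref{goursat} with zero data at $r=0$, so it vanishes too.
\end{proof}

Let $\mu_\pm(\tau)=\sqrt{1+i\tau}\pm\sqrt{1-i\tau}$ and $\mu=\mu_+$. For $l=1,2$ we define
\[
\Lambda_lf(t)=\int_0^\infty\big(2f(t)-f(t+s)-f(t-s)\big)\nu_l(s)\,ds,
\]
where
\[
\nu_1(s)=\frac1\pi\int_1^\infty e^{-rs}\sqrt{r-1}\,dr,\qquad\nu_2(s)=\frac2\pi\int_1^\infty e^{-rs}\big(\sqrt{r^2-1}-\sqrt{r-1}\big)\,dr .
\]
Both kernels are positive and $O(s^{-2}e^{-s/2})$. The symbols of $\Lambda_1$ and $\Lambda_2$ are $\mu-2$ and $\mu^2-2\mu$. To see this, use $\mu^2=2+2\sqrt{1+\tau^2}$ and the two formulas
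\begin{gather*}
\int_0^\infty(2-2\cos\tau s)e^{-rs}ds=\frac2r-\frac{2r}{r^2+\tau^2},\\
\frac1\pi\int_0^\infty\Big(\frac1{w+1}-\frac1{w+z}\Big)\sqrt w\,dw=\sqrt z-1,
\end{gather*}
with $w=r-1$ or $w=r^2-1$.

\begin{lemma}[Evolution of the Kernel]\label{lem-k}
The kernel of $K=\Uc\Uc^*-1$ on $L^2(0,\infty)$ has the form $k(t,\frac{x+y}2)$, where $k=\alpha_0+\beta_0\cj$, $\alpha_0$ is real and $\partial_\xi\alpha_0=2\Re\beta_0$. For $\xi>0$ we have
\begin{gather}
k_t=i(\tfrac12\partial_\xi-\cj)k_\xi,\label{kt}\\
k_\xi+2k=-\Lambda_1k,\qquad k_{\xi\xi}+2k_\xi=\Lambda_2k.\label{kx}
\end{gather}
\end{lemma}

\begin{proof}
The kernel of $K$ is symmetric and continuous, and for $y\geq x$
\begin{equation}\label{Kker}
K(x,y)=U(x,y)+\int_y^\infty U(x,s)U(y,s)^Tds .
\end{equation}
In particular $|K|\leq C_\eps e^{\eps|t|-\xi/4}$. If $f\in C_0^\infty(0,\infty)$, then $\Uc^*f$ vanishes near $0$. So Lemma \ref{lem-U} and its adjoint give $L_0K=KL_0$ and $K_t=[B_0,K]$ on such functions, without boundary terms.

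The first identity says that $K=\alpha_0+\beta_0\cj$ satisfies $\partial_\xi\alpha_0=2\Re\beta_0$ and $\partial_r\beta_0=2i\Im\alpha_0$ in the open quadrant. By the decay in $\xi$, $\alpha_0$ is real. Then $\beta_0$, and hence $\alpha_0$, do not depend on $r$. By \eqref{Kker} on the diagonal, $k$ is smooth for $\xi>0$, with derivatives $O(e^{-\xi/4})$ locally in $t$.

The second identity reads $K_t=L_0[\partial_x,K]$, which is \eqref{kt}. Iterating it gives $k_{tt}=k_{\xi\xi}-\frac14k_{\xi\xi\xi\xi}$. With $\mu_\pm$ acting as Fourier multipliers in $t$, this factorizes as
\begin{equation}\label{factor}
(\partial_\xi-\mu_-)(\partial_\xi+\mu_-)(\partial_\xi-\mu_+)(\partial_\xi+\mu_+)k=0 .
\end{equation}

We now remove the first three factors. After mollification in $(t,\xi)$, we may assume that all the derivatives of $k$ satisfy the same bound as $k$. Let $\|f\|=\|e^{-|t|/16}f\|_{L^2(\R_t)}$. A multiplier which is holomorphic and bounded near the strip $|\Im\tau|\leq1/16$ acts for this norm, with norm at most twice its supremum on the strip. This follows by splitting $f$ at $t=0$ and using Plancherel's formula on the two boundary lines. Multipliers of polynomial growth act likewise on functions whose derivatives all have finite norm.

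On the strip, $\Re\mu_+>0$ and $|\Re\mu_-|\leq1/8$. Suppose that $f_\xi=Pf$ with $P\in\{\mu_+,\mu_-,-\mu_-\}$, and that $\|f(\xi)\|\lesssim e^{-\xi/4}$. Then
\[
\|f(\xi)\|=\|e^{-sP}f(\xi+s)\|\lesssim e^{-s/8}\to0\qquad(s\to+\infty).
\]
Applying this three times to \eqref{factor} gives $k_\xi=-\mu k$, and \eqref{kx} follows.
\end{proof}

\subsection{Concavity}

\begin{proposition}[Pointwise Inequalities]\label{prop-conc}
For $|\zeta|=1$ let $G_\zeta=M+\zeta\cdot(u-\omega)$. For $t\in\R$ and $x>0$,
\begin{align}
-\partial_xG_\zeta&\leq2G_\zeta+\Lambda_1G_\zeta,\label{I1}\\
\partial_x^2G_\zeta+2\partial_xG_\zeta&\leq\Lambda_2G_\zeta,\label{I2}\\
G_\omega&=-\Lambda_1\alpha_0-2D.\label{I0}
\end{align}
Here $D(t,x)\geq0$ is continuous up to $x=0$. If $D(t,0)=0$ for all $t$, then $u$ does not depend on $t$ for $x\geq0$.
\end{proposition}

\begin{proof}
Let $z^2=\zeta$ and $G=\frac12G_\zeta$. By \eqref{diag}, $G=\Gamma z\cdot z$. For $f\in L^2(0,\infty)$ set
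\begin{align*}
\ell_f(t,x)=k(t,x)z\cdot z&+2\int_0^\infty k(t,x+\tfrac s2)z\cdot f(s)\,ds\\
&+\int_0^\infty\!\!\int_0^\infty k(t,x+\tfrac{s+s'}2)f(s')\cdot f(s)\,ds\,ds' .
\end{align*}
This function is linear in $k$, so it satisfies \eqref{kx}. Let $f_x=f(\cdot-x)$, extended by zero. Completing the square with \eqref{Kker}, we find
\begin{equation}\label{square}
\ell_f(t,x)+\|f\|_{L^2}^2=G(t,x)+\big\|U(t,x,\cdot)^Tz+\Uc(t)^*f_x\big\|_{L^2(x,\infty)}^2 .
\end{equation}
The operator $\Uc^*-1$ is a Hilbert-Schmidt Volterra operator, so $\Uc^*$ is invertible on $L^2(x,\infty)$. Therefore
\begin{equation}\label{min}
G=\min_f\big(\ell_f+\|f\|_{L^2}^2\big),
\end{equation}
which expresses that $G$ is a concave function of $k$.

Fix a point $(t,x)$ and a minimizer $f$ for this point. The function $\ell_f+\|f\|^2_{L^2}-G$ is nonnegative everywhere and vanishes at $(t,x)$. Hence, at $(t,x)$,
\[
\ell_f\leq G,\qquad\partial_x\ell_f=\partial_xG,\qquad\partial_x^2\ell_f\geq\partial_x^2G,\qquad\Lambda_l\ell_f\leq\Lambda_lG,
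\]
the last inequality because $\nu_l\geq0$. Together with \eqref{kx}, this gives \eqref{I1} and \eqref{I2}.

Now take $z=1$ and $f=0$ in \eqref{square}. We have $2\ell_0=2\alpha_0+\partial_x\alpha_0=-\Lambda_1\alpha_0$. This gives \eqref{I0} with $D=\int_x^\infty|U(t,x,y)^T1|^2dy$.

If $D(\cdot,0)=0$, then \eqref{Kker} gives $k(t,\xi)1=0$ for all $t$ and $\xi$. Thus $k=\alpha_0(1-\cj)$ and $k_\xi=-2k$, so that $k_t=0$ by \eqref{kt}. By \eqref{min}, no $G_\zeta$ depends on $t$, and so neither does $u$.
\end{proof}

\section{Convergence to the Black Solitons}\label{sec-conv}

\subsection{Averaged Inequalities}

Let $\Pb$ now be ergodic. The results of Section \ref{sec-march} apply almost surely to both functions $u^\pm(t,x)=u(t,\pm x)$, $x\geq0$. The objects constructed there depend measurably on $u(0)$ and commute with time translations. The limits $\omega_\pm$ and the mass $\mathsf M=\int_\R\eta$ are conserved, so they are almost surely constant.

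Some of the quantities we meet may fail to be integrable, so we use the following lemma.

\begin{lemma}\label{lem-av}
Let $f\in L^1(\Pb)$ and let $F_0,F_1,F_2$ be measurable. Assume that, along almost every solution, the $F_l$ are smooth and $O(e^{|t|/4})$, and that $f\leq\partial_tF_0+\Lambda_1F_1+\Lambda_2F_2$. Then $\E f\leq0$.
\end{lemma}

\begin{proof}
Along solutions, $\Lambda_lF$ is the time derivative of
\[
\int_0^\infty\nu_l(s)\int_0^s\big(F(u(t-s'))-F(u(t+s'))\big)\,ds'\,ds .
\]
Hence $\int_0^Tf(u(t))\,dt\leq H(u(T))-H(u(0))$ for an almost surely finite measurable function $H$. Divide by $T$. The left side tends to $\E f$ almost surely, and the right side tends to $0$ in probability, by invariance.
\end{proof}

Let $q=u(0,0)$, $N=\E|q|^2$ and $N_\pm(x)=\E|u^\pm(0,x)|^2$. Averaging the equation and \eqref{jumprho}, we see that $\E u^\pm$ and $N_\pm$ are $C^1$ on $[0,\infty)$. With $p_\pm=(\E u^\pm)'(0)$, we have
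\begin{equation}\label{jumps}
p_++p_-=2g\,\E q,\qquad N_+'(0)+N_-'(0)=4gN .
\end{equation}

\begin{proposition}\label{prop-av}
The following assertions hold.
\begin{itemize}
\item[(i)] $\big|p_\pm-\E[(1-|q|^2)q]\big|\leq1-N-\frac12N_\pm'(0)$.
\item[(ii)] $\omega_\pm\cdot p_\pm\geq1-N$. If equality holds for both signs, then $\Pb$ is carried by the stationary states.
\item[(iii)] Almost surely, $g|q|^2\leq2-(\omega_++\omega_-)\cdot\E q-|\omega_+-\omega_-|$.
\item[(iv)] If $0<N<1$, then $g\sqrt N\leq1-N$.
\end{itemize}
\end{proposition}

\begin{proof}
We omit the sign $\pm$ when only one half-line is involved. We have
\[
\partial_xG_\zeta=-\eta+\zeta\cdot u_x,\qquad\partial_x^2G_\zeta=\rho_x-2\zeta\cdot(iu_t+\eta u).
\]
For almost every $x>0$, the variables $u_x$ and $\rho_x$ are integrable, and their expectations are the derivatives of $\E u$ and $\E\rho$.

(i) By \eqref{I2} and Lemma \ref{lem-av}, $\E[\rho_x-2\eta+2\zeta\cdot(u_x-\eta u)]\leq0$ for almost every $x$. Let $x\to0$ and optimize in $\zeta$.

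(ii) By \eqref{I1} and \eqref{I0},
\[
\eta-\omega\cdot u_x+4\min(D,1)\leq\Lambda_1(G_\omega-2\alpha_0).
\]
Lemma \ref{lem-av} and the limit $x\to0$ give $\omega\cdot p\geq1-N+4\E\min(D(0,0),1)$. In case of equality, $D(\cdot,0)=0$ almost surely, by invariance and continuity. We conclude with Proposition \ref{prop-conc}.

(iii) We add \eqref{I0} for the two half-lines, apply Lemma \ref{lem-av} and let $x\to0$. This gives
\begin{equation}\label{mass}
\mathsf M\leq2-(\omega_++\omega_-)\cdot\E q .
\end{equation}
Next, by \eqref{I1} and \eqref{I2}, the bounded function
\[
G=G^+_\zeta+G^-_{-\zeta}=\mathsf M-\int_{-x}^x\eta+\zeta\cdot\big(u(t,x)-u(t,-x)\big)-\zeta\cdot(\omega_+-\omega_-)
\]
satisfies $G_{xx}\leq(4+2\Lambda_1+\Lambda_2)G$. We test this against a nonnegative $\theta\in C_0^\infty(\R_t)$ and let $x\to0$.

The function $G$ converges uniformly to the constant $\mathsf M-\zeta\cdot(\omega_+-\omega_-)$, which is annihilated by the symmetric operators $\Lambda_l$. By the equation, $u_{xx}(t,x)-u_{xx}(t,-x)\to0$ as a distribution in $t$. So $G_{xx}\to4g\rho(t,0)$ by \eqref{jumprho}. Optimizing in $\zeta$, we get $g\rho(t,0)\leq\mathsf M-|\omega_+-\omega_-|$ for all $t$. With \eqref{mass}, this proves (iii).

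(iv) By \eqref{jumps}, one of the functions $N_\pm$, which we call $f$, satisfies $f'(0)\geq2gN$. Averaging \eqref{virial} gives $\frac14f''=\E[|u_x|^2+\frac12(\rho^2-1)]$ on $(0,\infty)$, up to an additive constant. This constant is zero, since $\E\en\in L^1(\R)$. The Cauchy-Schwarz inequality then gives $ff''\geq f'^2+2f(f^2-1)$. Consequently
\[
H=\frac{f'^2}{4f^2}-\frac{(1-f)^2}f\qquad\text{satisfies}\qquad H'=\frac{f'}{2f^3}\big(ff''-f'^2-2f(f^2-1)\big)\geq0
\]
as long as $f'>0$. If $H(0)>0$, then $f'\geq2\sqrt{H(0)}f$ on $[0,\infty)$, which is impossible because $f$ is bounded. So $H(0)\leq0$, and (iv) follows.
\end{proof}

\subsection{Rigidity}

\begin{theorem}[Invariant Measures]\label{th-rigid}
Let $g>0$. Every invariant Borel probability measure on $\Kc$ is carried by the stationary states.
\end{theorem}

\begin{proof}
By the ergodic decomposition we may assume that $\Pb$ is ergodic. Suppose that the conclusion fails. After a rotation, $\omega_+=\bar\omega_-=c+is$ with $0\leq c\leq1$. Set
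\[
a=\E\Re q,\qquad b=\E[(1-|q|^2)\Re q],\qquad p=\tfrac12(p_++\bar p_-),\qquad Y=\sqrt N .
\]
By \eqref{jumps} and Proposition \ref{prop-av} (i), (ii),
\[
\Re p=ga,\qquad|p-b|\leq1-N-gN,\qquad\omega_+\cdot p>1-N .
\]
Thus $cb\geq\omega_+\cdot p-|p-b|>gN$, so $b>gN$. It follows that $0<N<1$ and $|p|>1-N$. Expanding the inequality $|p-b|^2\leq(1-N-gN)^2$, we get
\begin{equation}\label{key}
0<b^2-g^2N^2<2g\big(ab-N(1-N)\big).
\end{equation}
In particular $ab>N(1-N)$, and $0<a\leq Y$.

Assume first that $|q|\leq1$ almost surely. Since $|q|$ and $1-|q|^2$ are negatively correlated,
\[
b\leq\E[(1-|q|^2)|q|]\leq(1-N)Y .
\]
This contradicts $ab>N(1-N)$. So $|q|>1$ with positive probability, and Proposition \ref{prop-av} (iii) gives
\begin{equation}\label{gsmall}
g<2(1-ca-|s|)\leq2(1-a).
\end{equation}

Now \eqref{key} implies $(b-ga)^2<g^2(a^2+N^2)-2gN(1-N)$. Writing $a=\sigma Y$ with $0<\sigma\leq1$, we deduce that
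\[
2(1-Y^2)<g(\sigma^2+Y^2).
\]
We insert two bounds for $g$ in this inequality. Proposition \ref{prop-av} (iv) gives $2Y<\sigma^2+Y^2$, that is, $d:=1-\sigma^2<(1-Y)^2$. The bound \eqref{gsmall} gives
\[
1-Y^2<(1-\sigma Y)(\sigma^2+Y^2)=\Big(1-Y+\frac{Yd}{1+\sigma}\Big)(\sigma^2+Y^2).
\]
Since $\sigma^2+Y^2=1+Y^2-d\leq1+\sigma$, the right side is at most
\[
(1-Y)(1+Y^2)+(2Y-1)d\leq(1-Y)(1+Y^2)+Y(1-Y)^2=1-Y^2 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-conv}]
Let $\Kc$ be the sublevel set corresponding to $E_0$, which we may assume nonempty. Let $\Sc$ be the set of stationary states in $\Kc$. It is the orbit of $b_\gamma$ if $E_0<E_\gamma(\kappa)$.

Consider solutions $u_n$ in $\Kc$, times $T_n\to+\infty$, and the measures $\Pb_n=T_n^{-1}\int_0^{T_n}\delta_{u_n(t)}\,dt$. It suffices to show that, along a subsequence, the $\Pb_n$-mean of the $H^1(-R,R)$ distance to $\Sc$ tends to $0$. By Lemma \ref{lem-flow} and the Krylov-Bogoliubov argument, we may assume that $\Pb_n$ converges weakly to an invariant measure $\Pb$. By Theorem \ref{th-rigid}, $\Pb(\Sc)=1$. This proves the claim for the $L^\infty(-R,R)$ distance.

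For the derivatives, we extract again so that $(\E_n|u_x|^2-\E|u_x|^2)\,dx$ converges vaguely to a finite measure $\nu$. Averaging \eqref{virial} gives $\int\chi'\,d\nu=0$ for all $\chi\in C_0^\infty(\R)$ with $\chi(0)=0$. Since $\nu$ is finite, $\nu=0$.

Let $\psi\in C_0^\infty(\R)$ be nonnegative and equal to $1$ on $[-R,R]$. Let $Q$ be a continuous extension to $\Kc$ of the function $\phi\mapsto\int\psi|\phi'|^2$ on $\Sc$. Then $\E_n[\int\psi|u_x|^2-Q(u)]\to0$. On the other hand, integrating the cross term by parts,
\[
\int\psi|u_x-\phi'|^2=\int\psi|u_x|^2-Q(u)+o(1)
\]
uniformly as the distance in $\Kc$ from $u$ to $\phi\in\Sc$ tends to $0$. All these terms are bounded, so the claim follows.
\end{proof}

\section{Instability of the Black Solitons}\label{sec-inst}

We now allow both signs of $g$. Let $\phi$ be as in Theorem \ref{th-inst} and $T=\phi(0)$. For $x>0$ we have $\phi'=1-\phi^2$. For the kink $T=0$. For $b_\gamma$ we have $1-T^2=gT$ and $-1<T<0$.

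Let $H=-\frac12\partial_x^2+g\delta$. Writing $u=\phi+a+ib$ and $w=(a,b)$, equation \eqref{eq} becomes $w_t=\mathcal Aw+\mathcal N(w)$, where
\[
\mathcal A(a,b)=(L_-b,-L_+a),\qquad L_-=H+\phi^2-1,\qquad L_+=H+3\phi^2-1 .
\]
The nonlinearity $\mathcal N$ is a sum of bounded quadratic and cubic maps on $H^1$.

\subsection{Linear Instability}

\begin{proof}[Proof of Theorem \ref{th-inst} (i)]
Let $\Re\lambda>0$ and $\lambda\neq1$. Set
\[
s=\sqrt{1+\lambda},\qquad\alpha_\pm=\tfrac12\big(s\pm\sqrt{1-\lambda}\big).
\]
Then $\Re\alpha_\pm>0$, $\alpha_+^2+\alpha_-^2=1$ and $2\alpha_+\alpha_-=\lambda$. For $\alpha=\alpha_\pm$ and $x>0$, the function $b=e^{-2\alpha x}(\alpha+\phi)$ satisfies
\[
L_-b=\alpha b',\qquad L_+b'=-4\alpha(1-\alpha^2)b .
\]
With $a=\alpha b'/\lambda$, we thus have two independent decaying solutions of $\mathcal A(a,b)=\lambda(a,b)$ on $x>0$. A combination of them extends to an odd eigenfunction if $a(0)=b(0)=0$. It extends to an even eigenfunction if $(a',b')(0)=g(a,b)(0)$.

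For $b_\gamma$ we use odd extensions. We have $b(0)=\alpha+T$ and $b'(0)=1-T^2-2\alpha(\alpha+T)$. The determinant of the two vectors $(b,\lambda a)(0)$ equals
\[
(\alpha_+-\alpha_-)(s+T)(s^2+Ts+T^2-1).
\]
It vanishes for $s=\frac12(\sqrt{4-3T^2}-T)$. Then $\lambda=s^2-1=-T(s+T)$ lies in $(0,1)$ and has the announced value.

For $\kappa$ we use even extensions. Let $d=\alpha_+^2-\alpha_-^2$, so that $d^2=1-\lambda^2$. The two vectors $(b'-gb,\lambda(a'-ga))(0)$ are $(\mp d-g\alpha_\pm,\,-\lambda^2\pm g\alpha_\pm d)$. Their determinant is $(\alpha_+-\alpha_-)P(\lambda)$, where
\[
P(\lambda)=2(s+g)\lambda^2+g^2s\lambda-g .
\]
If $g>0$, then $P(0)<0<P(1)$, and we recover the real eigenvalue of \cite{ILR}.

Let $g<0$. For $\lambda>0$, the arithmetic-geometric mean inequality and $s\geq\sqrt\lambda$ give
\[
P\geq|g|\big(2\sqrt2\lambda^2-2\lambda^2+1\big)>0 .
\]
On the imaginary axis, write $\lambda=i\sinh2\theta$, so that $s=\cosh\theta+i\sinh\theta$ and
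\[
\Im P=\sinh2\theta\,\cosh\theta\,(g^2-4\sinh^2\theta).
\]
For $\theta=0$ we have $P=-g$. For $g=\pm2\sinh\theta$ we have $P=-ge^{\pm4\theta}$. So $P$ has no zero on $i\R$.

The zeros of $P$ are bounded, locally uniformly in $g$. By Rouch\'e's theorem, their number in $\{\Re\lambda>0\}$ does not depend on $g<0$. As $g\to0^-$, two zeros tend to $0$. They satisfy $\lambda^2=\frac g2(1-\frac\lambda2+O(g))$, and therefore
\[
\lambda=\pm i\sqrt{|g|/2}+|g|/8+O(|g|^{3/2}).
\]
Hence, for every $g<0$, the function $P$ has a pair of non-real zeros with positive real part.
\end{proof}

\subsection{Nonlinear Instability}

\begin{proof}[Proof of Theorem \ref{th-inst} (ii)]
Let $H_+$ be the nonnegative part of $H$. It differs from $H$ by an operator of rank at most one. So $\mathcal A$ is a relatively compact perturbation of $(a,b)\mapsto(H_+b,-(H_++2)a)$, whose spectrum lies in $i\R$. The spectrum of $\mathcal A$ off $i\R$ thus consists of eigenvalues. Their real parts are bounded, because $\mathcal A$ is a bounded perturbation of a skew-adjoint operator.

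By (i), we can choose an eigenvalue $\lambda$, with $\sigma=\Re\lambda>0$, such that $\mathcal A$ has no spectrum in $\{\Re z\geq2\sigma\}$. Let $w_{10}=(a_0,b_0)$ be an eigenvector, real if $\lambda$ is real, and let $w_{01}=\bar w_{10}$. Note that $a_0\ne0$, since $\lambda b_0=-L_+a_0$.

Given $n$, we invert $k\lambda+l\bar\lambda-\mathcal A$ successively for $2\leq k+l\leq n$. This produces $w_{kl}$ in the domain of $\mathcal A$ such that
\[
W(t)=\sum_{1\leq k+l\leq n}e^{(k\lambda+l\bar\lambda)t}w_{kl}
\]
is real and solves the equation up to an error $O(e^{(n+1)\sigma t})$ in $H^1$ for $t\leq0$.

The group $e^{-itH}$ is unitary for a norm equivalent to that of $H^1$. The other terms of the equation are Lipschitz on the unit ball of this norm, with some constant $C_0$. Choose $n$ with $n\sigma>C_0$, and let $w$ be the solution with $w(t_0)=W(t_0)$. By Gronwall's lemma and a continuity argument, there are $t_1<0$ and $C$, independent of $t_0$, such that
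\[
\|w(t)-W(t)\|_{H^1}\leq Ce^{(n+1)\sigma t},\qquad t_0\leq t\leq t_1 .
\]
For these times, $|u|^2-\phi^2=4\phi\Re(e^{\lambda t}a_0)+O(e^{2\sigma t})$ in $L^2$. We can therefore fix $t_*\leq t_1$ and $\eps>0$ such that $\||u(t_*)|^2-\phi^2\|_{L^2}\geq\eps$ for all $t_0<t_*$. This norm is a lower bound for the $d_0$ distance to the orbit of $\phi$, up to the constant due to the rescaling of $x$. Since $W(t_0)\to0$ in $H^1$ as $t_0\to-\infty$, we obtain (ii) after a time translation.

The stability of $\mathcal G_\gamma$ is \cite[Theorem 1.3 (i)]{ILR}, so the proof of Theorem \ref{th-inst} is complete.
\end{proof}

\subsection{Breathers}

\begin{proof}[Proof of Proposition \ref{prop-breather}]
We recall the dark multi-soliton formula \cite{ZS,Hi}. Let $\epsilon_k=c_k\exp(-2\sin\varphi_k\,(x-t\cos\varphi_k))$ and, for $l=0,\pm1$,
\[
F_l=\sum_{J\subset\{1,2,3\}}\ \prod_{k\in J}e^{2il\varphi_k}\epsilon_k\prod_{\substack{k,k'\in J\\k<k'}}\frac{\sin^2\frac12(\varphi_k-\varphi_{k'})}{\sin^2\frac12(\varphi_k+\varphi_{k'})}.
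\]
Then $u=F_1/F_0$ solves $iu_t+\frac12u_{xx}+\eta u=0$, with $\eta=1-F_1F_{-1}/F_0^2=\partial_x^2\log F_0$. These identities are analytic in the parameters.

We take $\varphi_{1,2}=\frac\pi2\pm i\theta$ with $\theta>0$, $\varphi_3=\frac\pi2$, $c_1=c_2=\eps\in\R$ and $c_3>0$. Then $F_0$ is real and $F_{-1}=\bar F_1$, so that $\eta=1-|u|^2$. With $\Omega=\sinh2\theta$,
\[
F_0=A_0+\eps A_1\cos\Omega t,\qquad F_1=B_0+\eps B_1\cos(\Omega t-2i\theta).
\]
Here, writing $w=c_3e^{-2x}$, $r=e^{-2x\cosh\theta}$ and $\varsigma=\tanh^2(\theta/2)$,
\begin{align*}
A_0&=1+w-\eps^2r^2(1+\varsigma^2w)\sinh^2\theta,&A_1&=2r(1-\varsigma w),\\
B_0&=1-w-\eps^2r^2(1-\varsigma^2w)\sinh^2\theta,&B_1&=-2r(1+\varsigma w).
\end{align*}
We impose at $x=0$ the two conditions
\begin{equation}\label{robin}
\frac{B_0'}{B_0}-\frac{A_0'}{A_0}=g,\qquad\frac{B_0'}{B_0}-\frac{B_1'}{B_1}=0 .
\end{equation}
For $\eps=0$ and $T=\frac{1-c_3}{1+c_3}$, they read
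\[
\frac{1-T^2}T=g,\qquad\Big(2+\frac{1-T^2}{T(T+\cosh\theta)}\Big)\cosh\theta=0 .
\]
Since $g<0$, this system has the solution $T=b_\gamma(0)\in(-1,0)$, $2\cosh\theta=|T|+|T|^{-1}$. Its Jacobian in $(T,\theta)$ is triangular and invertible. By the implicit function theorem, \eqref{robin} can be solved for small $\eps\ne0$, and then $F_0>0$ for $x\geq0$.

By the second condition, $u_x=(B_0'/B_0-\partial_xF_0/F_0)u$ at $x=0$. The factor is real, so $j(t,0)=0$. Hence $\int_0^\infty\eta=-(\partial_xF_0/F_0)(t,0)$ does not depend on $t$. Evaluating it when $\cos\Omega t=0$ and using the first condition, we get $u_x(t,0)=gu(t,0)$ for all $t$.

Thus $u(t,|x|)$ is a periodic finite energy solution of \eqref{eq}. It is not stationary, because $\Im u=\eps\Omega B_1\sin(\Omega t)/F_0$. Its orbit is compact and disjoint from the stationary states, so it stays at a positive distance from them on some bounded interval.
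\end{proof}

\end{document}
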